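# Low-rank tensor completion in polynomial time at the information-theoretic threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** A real $n\times\dots\times n$ tensor of order $k\ge3$ and constant CP rank $r$ has $O(n)$ parameters. Yet for $r\ge2$, known polynomial-time completion algorithms need about $n^{k/2}$ uniformly random entries, even for noiseless tensors with Gaussian factors. We remove this gap for all tensors whose factors satisfy a mild anticoncentration condition, including random and smoothed tensors. Our algorithm succeeds as soon as every slice contains $r$ observed entries, which is the first moment at which completion is possible. It tolerates arbitrary entrywise noise below a constant level using $(1+\varepsilon)n\log n$ entries. For Gaussian factors and Gaussian noise of any constant variance, it attains the parametric error rate from $n^{1+o(1)}$ entries.

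## 1. Introduction

Fix $k\ge3$ and $r\ge1$. Let $V$ be the disjoint union of *modes* $V_1,\dots,V_k$, each of size $n$, and let $E=V_1\times\dots\times V_k$. A *configuration* $x$ assigns a row $x_v\in\mathbb R^r$ to each vertex $v\in V$. It defines the tensor
$$T(x)_e=\sum_{\ell=1}^r\prod_{v\in e}x_{v,\ell}\qquad(e\in E).$$
These are exactly the real tensors of CP rank at most $r$. We observe $T=T(x)$, possibly with noise, at independent uniform *samples* $e_1,e_2,\ldots\in E$. The goal is to recover $T$.

### Previous results

Nie, Tang and Zhou [NTZ] study noisy completion for $k=3$, $r=1$. They prove that a biquadratic model is stable under sufficiently small, unquantified noise, and they propose a semidefinite relaxation. Their model needs an observation in every fiber along the third mode, hence about $n^2\log n$ uniform samples. Cifuentes and Li [CL] obtain stable rank-one recovery from $\tilde O(n^{k/2})$ samples.

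For constant rank, the best polynomial-time bound under uniform sampling is $n^{k/2}$, up to logarithmic factors [JO, BM, PS, MS, LM, XYZ, CLPC, SZ]. Barak and Moitra [BM] conjectured that this is necessary for noisy completion. Smaller bounds are known in three special settings:

- for noiseless tensors of rank one, by linear algebra [SZ, GL];
- given known vectors that correlate with all the factors [YX];
- under designed, nonuniform sampling, as in [LMSZ].

Hamaguchi and Tanigawa [HT] proved that $n\log n+(r+o(1))n\log\log n$ samples determine a generic tensor, and that about $n\log n+(r-1)n\log\log n$ are necessary. Their proof is not algorithmic. They note that no polynomial-time algorithm with $O(n\log n)$ samples was known, "even experimentally". Luo, Ma, Stephan and Zhu [LMSZ] write that for rank greater than one, "all existing results under uniform sampling support the conjectured statistical-to-computational gap".

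### New results

We write $|\cdot|$ for the Euclidean norm. The norms $\|\cdot\|_p$ are normalized, so that $\|T\|_p^p=\operatorname{avg}_e|T_e|^p$ and $\|x\|_p^p=\operatorname{avg}_v|x_v|^p$. For a polynomial $q$, $|q|$ is the norm of its coefficient vector. "Whp" means with probability tending to $1$ as $n\to\infty$.

**Definition.** Fix $K\ge1$ and a sequence $\vartheta_n\to0$. A configuration is *diffuse* if, in every mode $V_j$:

- **(D1)** $\operatorname{avg}_{v\in V_j}\exp(|x_v|^2/K)\le2$.
- **(D2)** For every polynomial $q$ of degree at most $2$ with $|q|=1$ and every $s>0$, the fraction of $v\in V_j$ with $|q(x_v)|\le s$ is at most $Ks^{1/K}+\vartheta_n$.

For a tuple $f$ of vertices, let $x_f\in\mathbb R^r$ be the coordinatewise product of the rows $x_u$, $u\in f$. We say $x$ is in *general position* if $|\det(x_{f_1},\dots,x_{f_r})|\ge2^{-n}$ for every $j$ and all distinct $f_1,\dots,f_r\in\prod_{i\ne j}V_i$.

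Both properties hold whp when the rows are independent and subgaussian with bounded densities (Lemma 1). This covers Gaussian factors. It also covers the smoothed model, in which arbitrary bounded factors receive a Gaussian or uniform perturbation of any fixed size. Diffuse configurations have $\|T\|_2=\Theta(1)$.

Let $m^*$ be the first time at which every vertex lies in $r$ distinct samples. Before that time, some row $x_v$ is constrained by fewer than $r$ linear equations, so $T$ is not determined. By the coupon collector theorem [ER],
$$m^*=n\big(\log n+(r-1)\log\log n+O_P(1)\big).$$

**Theorem A (exact completion).** Let $x$ be diffuse and in general position. Given $L\ge 1$ and the first $m^*$ noiseless observations, an algorithm running in time $\operatorname{poly}(n,L)$ whp outputs $\hat x$ with $\|T(\hat x)-T\|_\infty\le2^{-L}$.

**Theorem B (arbitrary bounded noise).** For every $\varepsilon>0$ there are $\eta_0,C>0$, depending only on $k,r,K,\varepsilon$, with the following property. Let $x$ be diffuse, and let $Y=T+\xi$ for any fixed tensor $\xi$ with $\|\xi\|_\infty\le\eta$, where $0<\eta\le\eta_0$. From $(1+\varepsilon)n\log n$ samples of $Y$, an algorithm running in time $\operatorname{poly}(n,\log(1/\eta))$ whp outputs $\hat x$ with $\|T(\hat x)-T\|_2\le C\eta$.

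**Theorem C (Gaussian noise of any size).** Fix $\rho,\sigma>0$. Let $x_v=b_v+\rho g_v$, where the $b_v$ are arbitrary with $|b_v|\le K$ and the $g_v$ are independent standard Gaussian vectors. Suppose each observation has independent $N(0,\sigma^2)$ noise. From $m$ samples, where
$$n\exp\big((\log n)^{3/4}\big)\le m\le n^k,$$
a polynomial-time algorithm outputs $\hat x$ with $\|T(\hat x)-T\|_2=O_P(\sigma\sqrt{n/m})$.

The sample size in Theorem A is optimal, and so is the leading constant in Theorem B. The rate in Theorem C is that of least squares when the factors in all but one mode are known. Theorems B and C are new even for $k=3$, $r=1$.

The algorithms know the fixed parameters. Running time counts arithmetic operations, and singular vectors and square roots are needed only to inverse-polynomial accuracy. The constants are large, and we make no claim about growing rank.

### The idea

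The $n^{k/2}$ barrier comes from the signs of the factors, which form a $k$-XOR system. The magnitudes are easier. If we square the entries and average over all but two modes, we obtain a low-rank $n\times n$ matrix whose column space contains the squared factors.

Once the magnitudes are known, an entry has the form $\pm w_1\pm\dots\pm w_r$ with known $w_\ell$. By anticoncentration, its value usually determines all $r$ signs. A rank-$r$ problem thus splits into $r$ linear systems over $\mathbb F_2$.

Gaussian elimination cannot tolerate wrong equations, while the spectral estimate is accurate only on average. A screening step (Lemma 6) bridges this gap.

Averaging over modes appears in [YX]. Treating signs over $\mathbb F_2$ is standard in rank one [SSZ, SZ, GL]. The expansion argument in Section 5 follows the usual pattern of hitting-time proofs for random graphs.

### Why hypotheses of this kind are needed

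For $b\in\{0,1\}^n$, the tensor with entries $(-1)^{b_{i_1}+b_{i_2}+b_{i_3}}(1-2b_{i_4}b_{i_5})$ has rank two and bounded factors. Completing it from $n^{1.1}$ samples would predict the outputs of Goldreich's candidate pseudorandom generator with the XOR-AND predicate (see [OW]). So boundedness alone is unlikely to suffice.

Next, take a noisy $k$-XOR instance and multiply the label of each $e$ by $\prod_{v\in e}|g_v|$, with independent scalar Gaussians $g_v$. This produces samples of a Gaussian rank-one tensor with a small fraction of flipped signs. Tolerating a constant fraction of gross outliers would therefore solve noisy $k$-XOR. The noise model of [BM] permits such outliers, so our results are consistent with their conjecture.

## 2. Preliminaries

Constants $c,C>0$ depend only on the fixed parameters and on constants chosen earlier. All $o(1)$ terms are uniform over the inputs. Until Section 7, observations are entries of a fixed tensor $Y=T+\xi$.

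We write $\circ$ for the coordinatewise product and $\operatorname{abs}$ for the coordinatewise absolute value. If $e=(v,f)$, then $T_e=\langle x_v,x_f\rangle$. By (D1), $\max_v|x_v|=O(\sqrt{\log n})$, and $\|x\|_p$ and $\|T\|_p$ are bounded for each fixed $p$. Telescoping over the modes gives
$$\|T(z)-T(x)\|_2\le C\|z-x\|_2\quad\text{when }\|x\|_2,\|z\|_2=O(1).\tag{1}$$

A *$\Lambda$-regauging* of $x$ is a configuration $x'_{v,\ell}=\lambda_{j,\ell}\,x_{v,\pi(\ell)}$ for $v\in V_j$, where $\pi$ is a permutation, $\prod_j\lambda_{j,\ell}=1$, and $\Lambda^{-1}\le|\lambda_{j,\ell}|\le\Lambda$. It has the same tensor. If $x$ is diffuse, so is $x'$, with a constant depending on $K$ and $\Lambda$.

**Lemma 1.** Suppose the rows are independent, have densities at most $K_0$, and satisfy $\mathbb E\exp(|x_v|^2/K_0)\le2$. Then whp $x$ is diffuse, with $K=K(r,K_0)$, and in general position.

*Proof.* Chebyshev's inequality gives (D1) for $K\ge2K_0$.

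We use the following consequence of the Carbery–Wright inequality [CW]. If $q$ has degree at most $p$ in $N$ variables, $|q|\ge1$ and $B\ge1$, then
$$\operatorname{vol}\{y\in[-B,B]^N:|q(y)|\le s\}\le C_{p,N}B^Ns^{1/p}.\tag{2}$$
Let $q$ be such a polynomial, of bounded degree and in boundedly many rows. Then $\mathbb P(|q(x)|\le s)\le C/B+CB^Ns^{1/p}$, which is at most $Cs^c$ for a suitable $B$.

The sets $\{y:|q(y)|\le s\}$ with $\deg q\le2$ have bounded VC dimension. The symmetrization proof of the VC inequality uses only independence, so it gives (D2) with $\vartheta_n=n^{-1/3}$.

For distinct $f_i$, the $r!$ terms of $\det(x_{f_1},\dots,x_{f_r})$ are distinct monomials. Hence this determinant is below $2^{-n}$ in absolute value with probability at most $C2^{-cn}$. There are only polynomially many determinants. ∎

**Lemma 2.** Let $x$ be diffuse and $n$ large.

(a) For every $\theta>0$ there is $s>0$ such that, for each $h\in\mathbb R^r$ and each nonempty set $I$ of modes, $|\langle h,x_f\rangle|\ge s|h|$ for all but a $\theta$-fraction of $f\in\prod_{j\in I}V_j$.

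(b) If $S\subseteq V_j$, $|S|\ge n/2$ and $\deg q\le2$, then $\sum_{v\in S}q(x_v)^2\ge cn|q|^2$.

*Proof.* (a) Take $s_0\le1$ small and write $f=(f',u)$. By (D2), except for a $\theta/2$-fraction of $f'$, all coordinates of all rows in $f'$ exceed $s_0$ in absolute value. Then $|h\circ x_{f'}|\ge s_0^{k-1}|h|$. Apply (D2) to the linear form $\langle h\circ x_{f'},\cdot\rangle$ and take $s=s_0^k$.

(b) By (D2), at least $n/4$ vertices of $S$ have $|q(x_v)|\ge c|q|$. ∎

A *batch of degree $d$* consists of the next $\operatorname{Poisson}(dn)$ samples. Each entry occurs in it independently $\operatorname{Poisson}(d/n^{k-1})$ times, and different batches are independent. Each vertex lies in $\operatorname{Poisson}(d)$ samples of the batch. Fix a constant $0<\kappa\le1$. A *small batch* has degree $\kappa\log n$. Whenever we draw a batch, we condition on all earlier ones.

**Lemma 3.** Fix modes $i\ne j$ and a function $g:E\to[-1,1]$. Take a batch of degree $d\in[\kappa\log n,\sqrt n]$. For $u\in V_i$ and $v\in V_j$, let $A_{uv}$ be the sum of $g(e)$ over the samples containing $u$ and $v$. Then $\mathbb E\|A-\mathbb EA\|_{\rm op}\le C\sqrt d$.

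*Proof.* The entries are independent. By symmetrization it suffices to bound $\mathbb E\|(\epsilon_{uv}A_{uv})\|_{\rm op}$ for independent random signs $\epsilon_{uv}$. Given $A$, this is at most $C(a+b\sqrt{\log n})$, where $a$ is the largest row or column norm of $A$ and $b=\max|A_{uv}|$ [BvH, Theorem 3.1 and Corollary 3.2].

Let $N_1$ and $N_2$ be the largest numbers of samples containing one vertex and one pair of vertices, respectively. Then $a\le\sqrt{N_1N_2}$ and $b\le N_2$. Poisson tail bounds give $\mathbb EN_1=O(d)$ and $\mathbb EN_2=O(1)$. Apply Cauchy–Schwarz. ∎

**Lemma 4.** Among at most $2n\log n$ samples, whp every set $U$ with $|U|\le n/\log^3n$ is met in two or more vertices by at most $2|U|$ samples.

*Proof.* A sample meets a set of size $s$ twice with probability at most $s^2/(2n^2)$. The failure probability is therefore at most
$$\sum_{1\le s\le n/\log^3n}\Big(\frac{ekn}{s}\Big)^s\Big(\frac{es\log n}{2n}\Big)^{2s}\le\sum_{s\ge1}\Big(\frac C{\log n}\Big)^s=o(1).\qquad∎$$

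## 3. Coarse recovery

In this section and the next, $x$ is diffuse.

### Magnitudes

For a tensor $Z$ and modes $i\ne j$, let $[Z]^{ij}$ be the matrix whose $(u,v)$ entry is the average of $Z_e$ over all $e\ni u,v$. Squares of tensors are taken entrywise.

**Lemma 5.** Suppose $\|Y\|_6=O(1)$ and, for some number $\sigma$, $\|[Y^2-T^2-\sigma^2]^{ij}\|_2\le\zeta$ for all $i\ne j$. Let $d\in[\kappa\log n,\sqrt n]$ and $\zeta+d^{-1/10}\le\varepsilon\le1$. From one batch of degree $d$ we can compute, in time $\operatorname{poly}(n)$, a list of at most $(C/\varepsilon)^C$ nonnegative configurations $a$, each with $\|a\|_4\le C$. Whp one of them satisfies
$$\|a-\operatorname{abs}x\|_4\le C\sqrt\varepsilon.$$

*Proof.* Fix $i\ne j$ and put $M=[T^2+\sigma^2]^{ij}$. Expanding the square gives
$$M_{uv}=\sigma^2+\sum_{\ell,\ell'}\Gamma_{\ell\ell'}\,x_{u,\ell}x_{u,\ell'}\,x_{v,\ell}x_{v,\ell'},\qquad \Gamma_{\ell\ell'}=\prod_{p\ne i,j}\operatorname{avg}_{w\in V_p}x_{w,\ell}x_{w,\ell'}.$$
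So $M$ has rank at most $r'=1+r(r+1)/2$.

By Lemma 2(b), $\Gamma_{\ell\ell}\ge c$. By the same lemma, the normalized Gram matrix on $V_j$ of the constant $1$ and the quadratic monomials has least eigenvalue at least $c$. Hence for each $\ell$ there is a function $\phi$ on $V_j$ with $\|\phi\|_2\le C$ that has $\operatorname{avg}_v\phi_vx_{v,\ell}^2=1/\Gamma_{\ell\ell}$ and is orthogonal to $1$ and to the other quadratic monomials. Then
$$\tfrac1nM\phi=(x_{u,\ell}^2)_{u\in V_i}.\tag{3}$$

Put $\tau=d^{1/4}$ and $g(e)=\min(Y_e^2,\tau)$, and form $A$ as in Lemma 3. We have $\frac nd\mathbb EA=[g]^{ij}$ and $\|g-Y^2\|_2^2\le\|Y\|_6^6/\tau$. Bounding the operator norm by the Frobenius norm gives
$$\|\tfrac nd\mathbb EA-M\|_{\rm op}\le n(\zeta+Cd^{-1/8}).$$
Lemma 3, applied to $g/\tau$, and Markov's inequality give $\frac nd\|A-\mathbb EA\|_{\rm op}\le nd^{-1/8}$ whp. Therefore the best rank-$r'$ approximation $\hat M$ of $\frac ndA$ satisfies $\|\hat M-M\|_{\rm op}\le C\varepsilon n$.

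By (3), the vector $(x_{u,\ell}^2)_u$ lies within $C\varepsilon$ of the column space of $\hat M$ in the norm $\|\cdot\|_2$. It also has bounded norm. Take an $\varepsilon$-net of a ball of radius $C$ in that space. Replace negative entries by zero and take entrywise square roots. Do this for each mode $i$, and list all ways of choosing one such vector for each pair $(i,\ell)$. The inequality $|\sqrt\alpha-\sqrt\beta|^4\le|\alpha-\beta|^2$ gives the claim. ∎

### Screening

The next lemma turns accuracy on average into accuracy at *every* retained vertex. Let $G$ be either $\{\pm1\}^r$ or its trivial subgroup. Put $\operatorname{dist}_G(y,y')=\min_{g\in G}|y-g\circ y'|$.

**Lemma 6.** For every $\gamma>0$ there is $B$, and for every $\Delta>0$ there is then $\varepsilon>0$, with the following property. Suppose $\|\xi\|_\infty\le\varepsilon$, and we know $z$ with $\operatorname{avg}_v\operatorname{dist}_G(x_v,z_v)^2\le\varepsilon^2$. From one small batch we can find a set $S$ such that whp $|V\setminus S|\le\gamma n$ and
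$$|z_v|\le B,\qquad\operatorname{dist}_G(x_v,z_v)\le\Delta\qquad\text{for all }v\in S.$$

*Proof.* Choose $B$ so that at most $\gamma n/2$ vertices have $|x_v|>B-1$. Choose $\theta\in(0,1/10)$ with $(4e\theta)^{\kappa/2}\le e^{-2}$. Take $s$ from Lemma 2(a) for the fraction $2^{-r}\theta$, and put $\delta=s\Delta/3$.

Call an entry $e$ *consistent* if $|Y_e-\langle g,z_e\rangle|\le\delta$ for some $g\in G$. With $d=\kappa\log n$, let $S$ consist of the vertices $v$ that have $|z_v|\le B$ and lie in at least $d/2$ consistent samples.

Call a vertex $u$ *accurate* if $|x_u|\le B'$ and $\operatorname{dist}_G(x_u,z_u)\le\sqrt\varepsilon$. For $B'\ge B$ large and then $\varepsilon$ small, at most $\theta n$ vertices are inaccurate. So, for each $v$, all but a $\theta$-fraction of the entries $(v,f)$ have only accurate vertices in $f$. For such $f$, there is $g_f\in G$ with $|z_f-g_f\circ x_f|\le C\sqrt\varepsilon$.

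Suppose $|z_v|\le B$ and $\operatorname{dist}_G(x_v,z_v)>\Delta$. If $f$ is accurate and $(v,f)$ is consistent, then for some $g\in G$,
$$|\langle x_v-g\circ z_v,\,x_f\rangle|\le\delta+\varepsilon+C\sqrt\varepsilon\le2\delta<s\,|x_v-g\circ z_v|,$$
provided $\varepsilon$ is small. By Lemma 2(a), this holds for at most a $\theta$-fraction of $f$. The number of consistent samples at $v$ is thus Poisson with mean at most $2\theta d$. It reaches $d/2$ with probability at most $(4e\theta)^{d/2}\le n^{-2}$. Whp no such $v$ enters $S$.

Now suppose $v$ is accurate and $|x_v|\le B-1$. Then $|z_v|\le B$, and $(v,f)$ is consistent for every accurate $f$. The Poisson mean is now at least $0.9d$, so $v\in S$ with probability $1-o(1)$. By Markov's inequality, whp $|V\setminus S|\le\gamma n/2+k\varepsilon n+o(n)\le\gamma n$. ∎

### Signs

**Lemma 7.** For every $\varepsilon'>0$ there is $\varepsilon>0$ with the following property. Suppose $\|\xi\|_\infty\le\varepsilon$, and we know $a\ge0$ with $\|a-\operatorname{abs}x\|_2\le\varepsilon$. From two small batches we can compute $z$ with $\operatorname{abs}z=a$ such that whp $\|z-x'\|_2\le\varepsilon'$ for a $1$-regauging $x'$ of $x$.

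*Proof.* Let $\omega_v\in\{\pm1\}^r$ be a sign vector of $x_v$. Take $\theta>0$ small, and take $s$ from Lemma 2(a). Apply Lemma 6 with $G=\{\pm1\}^r$ and $\gamma=\theta$. Choose $\Delta$ so small that
$$|\langle g,\,a_e-\operatorname{abs}x_e\rangle|\le s/4\qquad\text{for all }e\subseteq S,\ g\in G.$$
We also require $\varepsilon\le s/4$.

For $e\subseteq S$, call $g\in G$ *feasible* if $|Y_e-\langle g,a_e\rangle|\le s/2$. Since $T_e=\langle\omega_e,\operatorname{abs}x_e\rangle$, the true pattern $\omega_e$ is always feasible. If another pattern $g$ is feasible, then
$$s\ge|\langle\omega_e-g,\operatorname{abs}x_e\rangle|=2|\langle h,x_e\rangle|,$$
where $h\ne0$ is the indicator vector of the coordinates on which $g$ and $\omega_e$ differ.

Let $E_0$ be the set of entries $e\subseteq S$ with exactly one feasible pattern. By Lemma 2(a), $E_0$ has density at least $1-(2^r+1)\theta$ in $E$. It is determined before the second batch is drawn.

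For each sample $e\in E_0$ of the second batch we learn $\omega_e$ *without error*. The equations $\hat\omega_e=\omega_e$, in unknown sign vectors $\hat\omega_v$, form $r$ consistent linear systems over $\mathbb F_2$. Take any solution and put $z_v=\hat\omega_v\circ a_v$.

Consider any $w\in\{\pm1\}^V$ with $w_e=-1$ on more than $\theta n^k$ entries of $E_0$. The batch misses all these entries with probability at most $e^{-\theta\kappa n\log n}$. There are only $2^{kn}$ vectors $w$, so whp this happens for none of them.

Fix $\ell$ and apply this to $w_v=\hat\omega_{v,\ell}\,\omega_{v,\ell}$. With $\theta'=(2^r+2)\theta$, we get
$$\prod_j\operatorname{avg}_{v\in V_j}w_v=\operatorname{avg}_e w_e\ge1-2\theta'.$$
Let $\lambda_{j,\ell}$ be the sign of the $j$th factor on the left. Then $\prod_j\lambda_{j,\ell}=1$, and $w_v=\lambda_{j,\ell}$ for all but $\theta'n$ vertices of $V_j$. For the corresponding regauging $x'$, Cauchy–Schwarz gives
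$$\|z-x'\|_2\le\varepsilon+2\|x\|_4(r\theta')^{1/4}.$$
This is at most $\varepsilon'$ when $\theta$ and $\varepsilon$ are small. ∎

### Selecting a candidate

**Lemma 8.** For every $C_0$ there is $\Lambda$, and for every $\varepsilon'>0$ there is then $\varepsilon>0$, with the following property. If $\|z\|_2\le C_0$ and $\|T(z)-T\|_2\le\varepsilon$, then $\|z-x'\|_2\le\varepsilon'$ for a $\Lambda$-regauging $x'$.

*Proof.* In each mode, the factor vectors of $x$ and $z$ span a space of dimension at most $2r$. Embed it isometrically in $\mathbb R^{2r}$, using the norm $\|\cdot\|_2$. We obtain bounded $2r\times r$ factor matrices $X_j,Z_j$, with $\sigma_{\min}(X_j)\ge c$ by Lemma 2(b). These range over a compact set independent of $n$.

For $k\ge3$, an $r$-term decomposition whose factor matrices have full column rank is unique up to permutation and scaling [Kr, SB]. So if the two tensors are equal, $Z$ is a regauging of $X$. The norm bounds bound the scalings above. Their product is $1$, so they are also bounded below. This defines $\Lambda$.

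If the lemma failed for some $\varepsilon'$, a convergent sequence of counterexamples with $\varepsilon\to0$ would contradict this conclusion. ∎

**Proposition 9.** There is $\Lambda$ such that the following holds for every $\varepsilon'>0$, provided $\|\xi\|_\infty$ is below a constant depending on $\varepsilon'$. From four small batches we can compute, in polynomial time, a configuration $z$ such that whp $\|z-x'\|_2\le\varepsilon'$ for a $\Lambda$-regauging $x'$.

*Proof.* Apply Lemma 5 with $\sigma=0$, $\zeta=C\|\xi\|_\infty$ and a small constant accuracy. Run Lemma 7 on every member of the list, using the same two batches, and discard runs with inconsistent equations. We obtain boundedly many candidates $z$, each with $\|z\|_4\le C_0$. Here $C_0$ does not depend on the accuracy.

Take $\Lambda$ and $\varepsilon$ from Lemma 8. By (1), for a small enough accuracy, whp some candidate has $\|T(z)-T\|_2\le\varepsilon/2$.

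On a fourth batch, choose the candidate minimizing $\frac1{dn}\sum_e(Y_e-T(z)_e)^2$. This statistic has mean $\|Y-T(z)\|_2^2$ and variance $\|Y-T(z)\|_4^4/(dn)=o(1)$. So the chosen candidate whp has
$$\|T(z)-T\|_2\le\varepsilon/2+2\|\xi\|_\infty+o(1)\le\varepsilon.$$
Apply Lemma 8. ∎

## 4. Refinement

Let $z$ be a configuration on $S\subseteq V$ and let $h$ be a perturbation of it. Let $Z_j$ and $H_j$ be the matrices of their rows in $S\cap V_j$. Define
$$(Dh)_e=\sum_{v\in e}\langle h_v,z_{e\setminus v}\rangle\quad(e\subseteq S),\qquad (Qh)_{j,\ell}=\sqrt n\,(Z_j^+H_j)_{\ell\ell}\quad(j\ge2).$$
Here $^+$ denotes the pseudoinverse. The map $D$ is the derivative of $T(\cdot)$ at $z$, and the equation $Qh=0$ fixes the scalings.

**Lemma 10.** If all singular values of all $Z_j$ lie in $[c\sqrt n,C\sqrt n]$, then
$$n^{1-k}|Dh|^2+|Qh|^2\ge c_1|h|^2$$
for a constant $c_1>0$.

*Proof.* Write $H_j=Z_jC_j+H_j'$ with $Z_j^{\mathsf T}H_j'=0$. Then $Dh$ is a sum of $k+1$ mutually orthogonal tensors. The one coming from $H_j'$ has squared norm at least $cn^{k-1}|H_j'|^2$.

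The remaining one is $(Z_1\otimes\dots\otimes Z_k)\Theta$ for an $r\times\dots\times r$ tensor $\Theta$, and has squared norm at least $cn^k|\Theta|^2$. The diagonal entries of $\Theta$ are $\sum_j(C_j)_{\ell\ell}$. For $\ell'\ne\ell$, the entry with index $\ell'$ in mode $j$ and $\ell$ elsewhere is $(C_j)_{\ell'\ell}$. These positions are distinct because $k\ge3$.

Finally, $|Qh|^2=n\sum_{j\ge2,\ell}(C_j)_{\ell\ell}^2$. The left side of the claim is therefore at least $c\sum_j(|H_j'|^2+n|C_j|^2)\ge c_1|h|^2$. ∎

**Lemma 11.** For every $B$ there are $\Delta,C>0$ with the following property. Suppose $\|\xi\|_\infty\le\eta$ with $0<\eta\le1$. Suppose we know $S$ and $z$ with $|V\setminus S|\le n/2$, and with $|z_v|\le B$ and $|z_v-x_v|\le\Delta$ on $S$. From one small batch, in time $\operatorname{poly}(n,\log(1/\eta))$, we can find $W\subseteq S$ and rows $y_v$ such that whp $|S\setminus W|=o(n)$ and
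$$\sum_{v\in W}|y_v-x_v'|^2\le Cn\eta^2$$
for a $2$-regauging $x'$. Moreover $|y_v|,|x'_v|\le B+1$ on $W$.

*Proof.* For small $\Delta$, Lemma 2(b) shows that Lemma 10 applies. The constants below do not depend on $\Delta$. Put $d=\kappa\log n$.

*Step 1: a well-conditioned sampled derivative.* Let $J$ consist of the rows of $d^{-1/2}D$ at the samples inside $S$. Then $\mathbb EJ^{\mathsf T}J=n^{1-k}D^{\mathsf T}D$.

The part of $J^{\mathsf T}J$ joining different modes consists of boundedly many matrices of the form in Lemma 3, each multiplied by $O(1/d)$. Whp it is within $o(1)$ of its mean in operator norm.

The rest of $J^{\mathsf T}J$ consists of one $r\times r$ diagonal block per vertex. Let $U_0$ be the set of vertices whose block differs from its mean by more than $c_1/4$ in operator norm. This set is computable. By Bernstein's inequality each vertex lies in it with probability at most $n^{-c}$, so whp $|U_0|\le n^{1-c/2}$.

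Starting from $U=U_0$, repeatedly add to $U$ any vertex lying in at least $4k$ samples that meet $U$. Whp this stops with $|U|\le2|U_0|$. Otherwise, after $|U_0|$ additions, at least $4k|U_0|/(k-1)>2|U|$ samples would meet $U$ twice, contradicting Lemma 4.

Put $W=S\setminus U$, and consider only $h$ supported on $W$. Each vertex of $W$ lies in fewer than $4k$ samples meeting $U$. Deleting these samples therefore decreases $|Jh|^2$ by at most $C|h|^2/d$. Let $\mathcal J$ consist of the remaining rows of $J$ together with $Q$, restricted to such $h$. Then
$$|\mathcal Jh|^2\ge\tfrac12c_1|h|^2.\tag{4}$$

*Step 2: fixing the scalings.* For $j\ge2$, let $p$ be row $\ell$ of $Z_j^+$, so that $|p|\le C/\sqrt n$. Put
$$\alpha=\sum_{v\in W\cap V_j}p_vz_{v,\ell},\qquad\beta=\sum_{v\in W\cap V_j}p_vx_{v,\ell}.$$
Then $\alpha=1+o(1)$ and $|\alpha-\beta|\le C\Delta$. Set $\lambda_{j,\ell}=\alpha/\beta$, and determine $\lambda_{1,\ell}$ from $\prod_j\lambda_{j,\ell}=1$. All these scalings are $1+O(\Delta)$.

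Let $x'$ be the resulting regauging, and let $h^*=x'-z$ on $W$. Then $Qh^*=0$. Also $h^*$ lies in the box $\mathcal B$ of vectors whose coordinates are at most $C_2\Delta$ in absolute value.

*Step 3: contraction.* With $e$ ranging over the samples inside $W$, define
$$F(h)=\big((d^{-1/2}T(z+h)_e)_e,\ Qh\big),\qquad b=\big((d^{-1/2}Y_e)_e,\ 0\big).$$
Whp $|b-F(h^*)|\le\eta\sqrt{2n}$, and every vertex lies in $O(d)$ samples. On $\mathcal B$, the gradient of $T(z+h)_e$ differs from its value at $h=0$ by $O(\Delta)$. Hence
$$|F(h)-F(h^*)-\mathcal J(h-h^*)|\le C\Delta|h-h^*|\qquad(h\in\mathcal B).\tag{5}$$

Start at $h=0$, and repeatedly replace $h$ by the projection of $h+\mathcal J^+(b-F(h))$ onto $\mathcal B$. By (4) and (5), for small $\Delta$,
$$|h_{\rm new}-h^*|\le\tfrac12|h-h^*|+C\eta\sqrt n.$$
After $O(\log(2/\eta))$ steps, output $y=z+h$. ∎

**Proposition 12.** For every $\gamma\in(0,1/4]$ there are $\eta_0,C$ with the following property. Suppose $\|\xi\|_\infty\le\eta$ with $0<\eta\le\eta_0$. From $\gamma n\log n$ samples, in time $\operatorname{poly}(n,\log(1/\eta))$, we can find $W$ and $(z_v)_{v\in W}$ such that whp, for some $C$-regauging $x'$,
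$$|V\setminus W|\le\gamma n,\qquad|z_v|,|x_v'|\le C\ \text{ on }W,\qquad\sum_{v\in W}|z_v-x'_v|^2\le Cn\eta^2.$$

*Proof.* Take $\kappa=\gamma/7$. Run Proposition 9, then Lemma 6 with the trivial group and parameter $\gamma/2$, then Lemma 11. The last two are applied to the regauging produced by the first. This uses six small batches.

The constants are chosen in this order: $\Lambda$ from Proposition 9, $B$ from Lemma 6, $\Delta$ from Lemma 11, $\varepsilon$ from Lemma 6, and finally $\eta_0$. ∎

## 5. Proof of Theorem A

**Lemma 13.** Whp, at time $m^*$, every nonempty $U\subseteq V$ with $|U|\le n/4$ contains a vertex $v$ lying in $r$ distinct samples that meet $U$ only in $v$.

*Proof.* Put $m_-=\lceil\frac23n\log n\rceil$ and $m_+=\lfloor2n\log n\rfloor$. Whp $m_-\le m^*\le m_+$. Since $k\ge3$, whp the first $m_+$ samples are distinct.

*Large sets.* Suppose $s=|U|>n/\log^3n$. A sample meets $U$ exactly once with probability at least $(s/n)(1-s/n)\ge3s/(4n)$. By Chernoff's bound, the probability that fewer than $rs$ of the first $m_-$ samples do so is at most $e^{-(s/16)\log n}$. There are at most $(ek\log^3n)^s$ sets of size $s$. A union bound and the pigeonhole principle settle all large sets.

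*Small sets.* Call a vertex *low* if it lies in fewer than $r+4k$ of the first $m_-$ samples. Call two vertices *near* if, among the first $m_+$ samples, they lie in one sample or in two intersecting samples.

For a fixed pair, the expected number of witnesses to nearness is $O(\log^2n/n)$. Given a witness, both vertices are low with probability at most $n^{-4/3+o(1)}$, because each other sample meets the pair with probability at least $(2-1/n)/n$. Summing over $O(n^2)$ pairs shows that whp no two low vertices are near.

Suppose $U$ violates the lemma and $|U|\le n/\log^3n$. Every vertex lies in at least $r$ samples at time $m^*$. So every low vertex of $U$ shares a sample with another vertex of $U$. These partners are not low, and distinct low vertices have distinct partners. Thus at least half of $U$ is not low.

Each vertex of $U$ that is not low lies in more than $4k$ samples meeting $U$ twice. Hence more than $2|U|$ samples meet $U$ twice, contradicting Lemma 4. ∎

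To prove Theorem A, apply Proposition 12 with $\gamma=1/4$ and $\eta=2^{-L-5kn^2}$. Whp it uses only samples before $m^*$. Lemma 13 holds for all sets simultaneously, so we may reuse those samples.

Let $U$ be the set of vertices whose rows have not yet been estimated, initially $V\setminus W$. While $U$ is nonempty, Lemma 13 provides $v\in U$ and $r$ equations
$$\langle x'_v,x'_{f_i}\rangle=T_{(v,f_i)}\qquad(1\le i\le r),$$
in which all rows in the $f_i$ are already estimated. Solve these equations using the estimates, and remove $v$ from $U$.

The true coefficient matrix has polylogarithmically bounded entries. By general position, its determinant is at least $c2^{-n}$ in absolute value, so its inverse has norm at most $2^{2n}$. Each step therefore multiplies the largest row error by at most $2^{3n}$, as long as that error is below $2^{-3n}$. There are at most $n/4$ steps, and the initial error is $O(\sqrt n\,\eta)$. The final entrywise error is below $2^{-L}$. ∎

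## 6. Proof of Theorem B

We prove a more general statement, which is also needed for Theorem C.

**Proposition 14.** For every $\varepsilon\in(0,1]$ there are $\eta_0,C$ with the following property. Let $x$ satisfy (D1). Suppose we know $t\ge1$ and a set $A\subseteq V$, with $N\ge\sqrt n$ vertices in each mode, such that $(x_u/t)_{u\in A}$ is diffuse. Suppose $\|\xi\|_\infty\le\eta t^{k-1}$ with $0<\eta\le\eta_0$. From a batch of degree $(1+\varepsilon)(n/N)^{k-1}\log n$, in time $\operatorname{poly}(n,\log(1/\eta))$, we can compute $\hat x$ such that whp $\|\hat x-x'\|_2\le C\eta$ for a $C$-regauging $x'$.

Theorem B follows from (1) by taking $A=V$ and $t=1$, with a smaller $\varepsilon$.

*Proof.* Split the batch at random into two independent batches, with rates $(\varepsilon/2)N^{1-k}\log n$ and $p=(1+\varepsilon/2)N^{1-k}\log n$ per entry.

Using the first, apply Proposition 12 with $\gamma=\varepsilon/20$ to the subtensor of $Y/t^k$ on $A$. Extend the resulting regauging to all of $V$, and write $y_u=x'_u/t$. We obtain $W\subseteq A$ and rows $z_u$, with $z_u$ and $y_u$ bounded on $W$, such that
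$$\sum_{u\in W}|z_u-y_u|^2\le CN\eta^2.\tag{6}$$
In particular $|z_f-y_f|\le C\sum_{u\in f}|z_u-y_u|$ for tuples $f\subseteq W$.

For each $v\in V$, let $\hat x_v$ minimize
$$\sum_f\big(t^{1-k}Y_{(v,f)}-\langle\hat x_v,z_f\rangle\big)^2,$$
where the sum runs over the samples $(v,f)$ of the second batch with $f\subseteq W$.

*Every regression is well conditioned.* Fix a unit vector $h$. By Lemma 2(a) there is a constant $s$ such that $|\langle h,y_f\rangle|\ge2s$ for all but a $\gamma$-fraction of the tuples $f\subseteq A$. At most a $\gamma$-fraction of these tuples leave $W$. By (6), for small $\eta_0$, at most a further $\gamma$-fraction have $|z_f-y_f|>s$.

The number of samples in the regression for $v$ with $|\langle h,z_f\rangle|\ge s$ is therefore Poisson with mean at least
$$(1-3\gamma)(1+\varepsilon/2)\log n\ge(1+\varepsilon/4)\log n.$$
For small $c$, it is below $c\log n$ with probability $o(1/n)$. Take a union bound over $v$ and over a fine net of the unit sphere of constant size. Whp, $\sum_fz_fz_f^{\mathsf T}\succeq(c'\log n)I$ for every $v$.

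*The total error is small.* It follows that
$$|\hat x_v-x'_v|^2\le\frac C{\log n}\sum_f\Big(\eta^2+|x_v|^2\sum_{u\in f}|z_u-y_u|^2\Big).\tag{7}$$
Whp the regressions use $O(n\log n)$ samples in total.

Fix $u\in W$ and a mode $V_j$ not containing $u$. Let $X_u$ be the sum of $|x_v|^2$ over the samples $(v,f)$ with $v\in V_j$ and $u\in f\subseteq W$. Their number is Poisson with mean at most $\mu=nN^{k-2}p$, and $v$ is uniform in $V_j$. By (D1), $\mathbb Ee^{X_u/K}\le e^\mu$. So $X_u>3K\mu$ has probability at most $e^{-2\mu}\le n^{-2}$.

Thus whp $X_u\le C(n/N)\log n$ for all $u$ and $j$. Summing (7) over $v$ and using (6) gives $\sum_v|\hat x_v-x_v'|^2\le Cn\eta^2$. ∎

## 7. Proof of Theorem C

The plan is to locate a subtensor on which the rows are so large that the noise is uniformly small by comparison. Put
$$d_0=\tfrac1{10}\exp\big((\log n)^{3/4}\big),\qquad t=\lceil(\log n)^{1/3}\rceil.$$
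Whp $x$ is diffuse, by Lemma 1. For each $w\in\{1,\dots,t\}^r$, a row lies within distance $1$ of $w$ with probability at least $2\beta$, where $\beta=e^{-Ct^2}=d_0^{-o(1)}$. Whp every mode has at least $\beta n$ such rows for every $w$. Fix an $x$ with these properties.

Steps 1, 3 and 4 each use one batch of degree $d_0$. Whp the first two batches contain no repeated entry. We may therefore couple their values to those of a fixed tensor $Y=T+\xi$ with independent Gaussian noise. Whp
$$\|\xi\|_\infty=O(\sqrt{\log n}),\qquad\|Y\|_6=O(1),\qquad\|[Y^2-T^2-\sigma^2]^{ij}\|_2\le n^{-1/3}.$$
For the last bound, note that the variables $2T_e\xi_e+\xi_e^2-\sigma^2$ are independent and centered, so the expected squared norm is $O(n^{2-k})$.

**Step 1: magnitudes.** Apply Lemma 5 with $\varepsilon=2d_0^{-1/10}$. The list has size $n^{o(1)}$. Whp it contains an $a$ for which at most $Cnd_0^{-1/5}$ vertices are *bad*, meaning $|a_v-\operatorname{abs}x_v|>1$. We run Steps 2 and 3 on every member of the list, discard runs that cannot be completed, and analyze this $a$.

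**Step 2: a diffuse set of large rows.** In each mode and for each $w\in\{1,\dots,t\}^r$, choose $\lfloor\beta n/(2t^r)\rfloor$ unused vertices with $|a_v-w|\le2$. This can be done greedily: at least $(1-o(1))\beta n$ vertices qualify for each $w$, and at most $\beta n/2$ are used. Call the chosen set $A$. It has $N=nd_0^{-o(1)}$ vertices in each mode.

We claim that $(x_u/t)_{u\in A}$ is diffuse. A vertex that is not bad and was chosen for $w$ satisfies $|\operatorname{abs}x_u-w|\le3$, so $x_u/t$ is bounded. For the bad vertices, Cauchy–Schwarz and (D1) give
$$\sum_{u\text{ bad}}e^{|x_u|^2/(2K)}\le Cnd_0^{-1/10}=o(N).$$
This proves (D1) with a new constant.

For (D2), suppose that $u$ is not bad, was chosen for $w$, and has $|q(x_u/t)|\le s$. Then, for some sign vector $g$, we have $|q(y)|\le s+C/t$ throughout the cube of side $1/t$ centered at $g\circ w/t$. These cubes have disjoint interiors and lie in $[-2,2]^r$. By (2), at most a $C(s+1/t)^{1/2}$ fraction of the points $w$ can occur. All $w$ received equally many vertices, and only $o(N)$ vertices are bad. This proves (D2).

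**Step 3: extension.** Apply Proposition 14 with $\varepsilon=1$ and $\eta=C(\log n)^{-1/6}$. The noise condition holds because $t^{k-1}\ge(\log n)^{2/3}$. The required degree is $d_0^{o(1)}$, so we can thin the second batch. Project each output row onto the ball of radius $\log n$, which contains the true row. We obtain a candidate $z$ with $\|z-x'\|_2=o(1)$.

**Step 4: selection.** Discard candidates with $\|z\|_2$ above a suitable constant. Choose among the rest by squared loss on the third batch, as in Proposition 9. The loss has mean $\sigma^2+\|T(z)-T\|_2^2$ and variance at most $n^{-1+o(1)}$. By Chebyshev's inequality and a union bound over the list, the chosen $z$ whp has $\|T(z)-T\|_2=o(1)$. Lemma 8 gives $\|z-x'\|_2=o(1)$ for a $C$-regauging $x'$.

**Step 5: the parametric rate.** Suppose $\delta=\|z-x'\|_2$ is small and $\max_v|z_v|\le\log n$. Define $D$ and $Q$ at $z$, with $S=V$. By Lemma 10,
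$$\mathcal H=n^{1-k}D^{\mathsf T}D+Q^{\mathsf T}Q\succeq c_1I.$$
Let $D_e$ be row $e$ of $D$. Using a fresh batch of degree $d'$, with observed values $Y_e$, put
$$\psi=\frac1{d'}\sum_eD_e^{\mathsf T}\big(Y_e-T(z)_e\big).$$
Replace $z$ by $z+\mathcal H^{-1}\psi$, and project the rows as in Step 3.

To analyze this update, let $X_j'$ be the factor matrices of $x'$. Rescale $x'$ by $\lambda_{j,\ell}=1/(Z_j^+X'_j)_{\ell\ell}$ for $j\ge2$, compensating in mode $1$. All scalings are $1+O(\delta)$. Call the result $x''$ and put $h=x''-z$. Then $Qh=0$ and $\|h\|_2\le C\delta$.

By multilinearity, $\|T-T(z)-Dh\|_2\le C\delta^2$ and $\|D\|_{\rm op}\le Cn^{(k-1)/2}$. Hence
$$|\mathbb E\psi-\mathcal Hh|=n^{1-k}\big|D^{\mathsf T}(T-T(z)-Dh)\big|\le C\delta^2\sqrt n.$$
Therefore
$$\|z_{\rm new}-x''\|_2\le C\delta^2+C|\psi-\mathbb E\psi|/\sqrt n.\tag{8}$$
The variance formula for Poisson sums gives
$$\frac1n\mathbb E|\psi-\mathbb E\psi|^2=\frac1{d'}\operatorname{avg}_e|D_e|^2\big(\sigma^2+(T-T(z))_e^2\big)\le\frac{C(\sigma^2+\delta^2\log^{2k}n)}{d'}.\tag{9}$$

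Put $d=m/n$. Perform $R=\lceil k\log n\rceil$ updates with $d'=d/(4R)$. By Markov's inequality, whp every update satisfies
$$\delta_{\rm new}\le\delta/2+d^{-1/2}\log^Cn.$$
The successive errors have sum $o(1)$, so the accumulated rescaling is $1+o(1)$ and the constants stay uniform. Since $d\le n^{k-1}$, we end with $\delta\le3d^{-1/2}\log^Cn$.

Perform one last update with $d'=d/4$. Because $d$ exceeds every power of $\log n$, (8) and (9) give error $O_P(\sigma/\sqrt d)$. By (1), the same bound holds for the tensor. The total expected number of samples is at most $0.8m$, so whp $m$ samples suffice. ∎
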